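\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}\newcommand{\vt}{\vartheta}
\newcommand{\PD}{\mathrm{PD}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cc}{\operatorname{cc}}\newcommand{\lra}{\leftrightarrow}

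\begin{document}
\title[The weighted interchange process with reversals]
{The Poisson--Dirichlet law for the weighted interchange process with reversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interchange process with reversals, weighted by
$\vt^{\#\text{loops}}$. On the complete graph we find the critical point
for every $\vt>0$. We prove that above it the rescaled cycle sizes converge
to a multiple of $\PD(\vt/2)$, or of $\PD(\vt)$ when there are no
reversals. The case $\vt=1$ is due to Schramm and to Bj\"ornberg, Kotowski,
Lees and Mi\l o\'s. We also prove the Poisson--Dirichlet law on expanders
and, for reflection-positive parameters, on tori of dimension at least
three. The last case includes the quantum Heisenberg antiferromagnet and
the \textsc{xy}-model.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The cycles of the interchange process, and of its variant with reversals,
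encode the correlations of several quantum spin systems. This was found by
T\'oth \cite{T} for the Heisenberg ferromagnet, by Aizenman and
Nachtergaele \cite{AN} for the antiferromagnet, and by Ueltschi \cite{U}
for a family containing both. In these representations a configuration
has weight $\vt^{\#\text{loops}}$, where $\vt$ is the dimension of the spin
space. It is conjectured \cite{GUW,U} that macroscopic loops, when present,
follow a Poisson--Dirichlet distribution, both on the complete graph and on
lattices of dimension at least three.

To our knowledge this has been proved only on the complete graph with
$\vt=1$: by Schramm \cite{S} without reversals, and by Bj\"ornberg,
Kotowski, Lees and Mi\l o\'s \cite{BKLM} with them. We give a different
argument, which allows any weight and does not need mean-field geometry.

\subsection{Definitions}

Let $G_n=(V,E)$ be a simple $D$-regular graph on $n$ vertices, where
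$n\to\infty$ along some sequence and $D$ may depend on $n$. Fix $\beta>0$,
$\vt>0$ and $\nu\in[0,1]$. A \emph{link} consists of an edge, a phase in
the circle $S^1=[0,1)$, and a mark, which is a \emph{cross} or a
\emph{bar}. Let $\rho$ be the measure on links with density $\nu\beta/D$
for crosses and $(1-\nu)\beta/D$ for bars. Let $\PP_\beta$ be the law of
the Poisson process with intensity $\rho$.

A configuration $\om$ of links divides $V\times S^1$ into \emph{loops}. A
loop runs along the circles $\{v\}\times S^1$ and traverses every link it
meets. It keeps its vertical direction at a cross and reverses it at a bar.
Write $\ell(\om)$ for the number of loops. We study the measure
\[
 \PP(d\om)=Z_n(\beta)^{-1}\,\vt^{\ell(\om)}\,\PP_\beta(d\om).
\]
The vertices $v$ for which $(v,0)$ lies on a given loop form a
\emph{cycle}, ordered cyclically by the loop. We write $\cC(v)$ for the
cycle of $v$, and $u\lra v$ if $u\in\cC(v)$. Let $\fX=(X_1,X_2,\dots)$ be
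the decreasing list of cycle sizes divided by $n$, completed by zeros.
Limits of $\fX$ are in distribution for the supremum norm.

We call the model \emph{oriented} if $\nu=1$, or if $\nu=0$ and the graphs
are bipartite. Every loop can then be traversed in a \emph{preferred
direction}. This is upwards if $\nu=1$. If $\nu=0$, it is upwards on one
side of the bipartition and downwards on the other. Put
\[
 j=\begin{cases}1&\text{in the oriented case},\\
 2&\text{otherwise},\end{cases}\qquad\quad \theta=\vt/j .
\]
Recall that $\PD(\theta)$ is the law of the decreasing rearrangement of
$B_1,(1-B_1)B_2,\dots$, where the $B_i$ are independent Beta$(1,\theta)$
variables.

\begin{definition}\label{def:PD}
The \emph{Poisson--Dirichlet law holds} if both of the following are true.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $v$ uniform in $V$,
$\limsup_n\PP(K\le|\cC(v)|\le\eps n)\to0$ as $K\to\infty$ and $\eps\to0$.
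\item Every subsequential limit of $\fX$ has the form $\fm\cY$, where $\cY$
has law $\PD(\theta)$ and $\fm\in[0,1]$ is a random variable independent of
$\cY$.
\end{enumerate}
\end{definition}

\subsection{Main results}

Let $\beta_c=\vt$ if $\vt\le2$, and
$\beta_c=2\frac{\vt-1}{\vt-2}\log(\vt-1)$ if $\vt>2$. Put $m(\beta)=0$ for
$\beta<\beta_c$. For $\beta\ge\beta_c$, let $m(\beta)$ be the largest root
in $[0,1)$ of
\[
 e^{-\beta m}=\frac{1-m}{1+(\vt-1)m}.
\]
Thus $m(\beta)>0$ for $\beta>\beta_c$.

\begin{thm}\label{thm:complete}
On the complete graph the Poisson--Dirichlet law holds for all $\vt>0$,
$\nu\in[0,1]$ and $\beta>0$. If $\vt\le2$ or $\beta\ne\beta_c$, then $\fX$
converges to $m(\beta)\cY$. Here $\cY$ has law $\PD(\vt/2)$ if $\nu<1$, and
$\PD(\vt)$ if $\nu=1$.
\end{thm}

For $\vt=1$, $m(\beta)$ is the density of the Erd\H os--R\'enyi giant
component, and we recover \cite[Theorem 1.1]{BKLM} and Schramm's theorem.

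\begin{thm}\label{thm:exp}
Suppose that the second largest eigenvalue of simple random walk on $G_n$
stays bounded away from $1$. If $\nu=0$, suppose also that $D\to\infty$,
and that either the graphs are bipartite or the smallest eigenvalue stays
bounded away from $-1$. Then the Poisson--Dirichlet law holds for all
$\vt,\beta>0$. If $\vt=1$ and $D\to\infty$, then $\fm=m(\beta)$.
\end{thm}

This covers Hamming graphs of fixed dimension and, for $\nu>0$, random
regular graphs of fixed degree at least three.

\begin{thm}\label{thm:torus}
Let $G_n=(\ZZ/L\ZZ)^d$ with $d\ge3$ and $L$ even, and let
$\vt\in\{2,3,\dots\}$. If $\nu\le\frac12$, the Poisson--Dirichlet law holds
for every $\beta>0$. If $\nu>\frac12$, it holds provided that
\begin{equation}\label{eq:F}
 \lim_{R\to\infty}\limsup_{L\to\infty}\Big(
 \frac1{R^{2d}}\sum_{u,v\in\{1,\dots,R\}^d}\PP(u\lra v)
 -\frac1{n^2}\sum_{u,v\in V}\PP(u\lra v)\Big)=0 .
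\end{equation}
\end{thm}

For $\vt=2$ we obtain $\PD(2)$ for the Heisenberg antiferromagnet ($\nu=0$)
and $\PD(1)$ for the \textsc{xy}-model ($\nu=\frac12$). Both have
long-range order for large $\beta$, so that $\PP(\fm>0)>0$; see
\cite{DLS,U,BKN} for these and other parameters. For the ferromagnet,
\eqref{eq:F} follows from the main theorem of a recent preprint \cite{OAI},
which we state in Section~\ref{sec:ferro}.

\begin{corollary}\label{cor:ferro}
Assume the spherical magnetization law of \cite{OAI}. On the
three-dimensional torus with $\vt=2$, $\nu=1$ and $\beta$ large, $\fX$
converges to $2m_*\cY$. Here $\cY$ has law $\PD(2)$ and $m_*>0$ is the
spontaneous magnetization.
\end{corollary}

Some questions remain open. We do not identify $\fm$ on the complete graph
at the first-order transition $\vt>2$, $\beta=\beta_c$. We do not show that
$\fm$ is deterministic in the generality of Theorems \ref{thm:exp} and
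\ref{thm:torus}. For the remaining parameters on tori, including $\vt=1$,
we only reduce the conjecture to the equidistribution property (P2) below.

\subsection{Outline and related works}

The proofs rest on one observation. Seen from a typical point, the average
of an observable over the next $T$ steps of a loop is close to its average
over the previous $T$ steps. This remains true after a bounded modification
of $\om$. If the modification joins the past of one long strand to the
future of another, the two strands must therefore have the same averages.
We make this precise in Section~\ref{sec:switch}.

We use the observation twice. In Section~\ref{sec:large} we count the
contacts of a strand with its own past, and deduce that long loops are
macroscopic. In Section~\ref{sec:PD} we count its contacts with a fixed
piece of loop, and deduce that two pieces meet in proportion to the product
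of their sizes. Adding or removing one link then gives the Ewens sampling
formula. The geometry of the graph enters in Section~\ref{sec:probes}.
Section~\ref{sec:complete} identifies $\fm$ on the complete graph.

The product rule for contacts is the unproved step in the heuristics of
\cite{GLU,GUW}; see also \cite{IT}. Our use of local modifications is in
the spirit of the indistinguishability theorem of Lyons and Schramm
\cite{LS}. The split, merge and twist mechanism behind the parameter
$\vt/2$ is explained in \cite{U,BKLM}. The balance of large cycles, needed
in Section~\ref{sec:complete}, was proved for $\vt=1$ in \cite{BKLM}.

For the weighted model on the complete graph with $\nu=1$, Bj\"ornberg
found large cycles when $\beta>\vt>1$ \cite{B1}, and the critical point for
integer $\vt$ \cite{B2}. For integer $\vt$, Bj\"ornberg, Fr\"ohlich and
Ueltschi \cite{BFU} showed that certain expectations agree with the
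Poisson--Dirichlet prediction. Macroscopic cycles or loops have been found
on the Hamming graph \cite{AKM} and on sparse random graphs \cite{Po,Kl}.
Elboim and Sly \cite{ES} found infinite cycles on $\ZZ^d$, $d\ge5$, for
$\vt=\nu=1$. Hammond and Helmuth \cite{HH} proved convergence to $\PD(1)$
for a different model, on asymmetric tori.

\section{Switches and probes}\label{sec:switch}

This section gives a discrete description of the loops and states a general
criterion, Theorem~\ref{thm:general}. To establish the Poisson--Dirichlet
law it is enough to show that every subsequence has a further subsequence
along which it holds. We therefore pass to subsequences freely.

\subsection{Definitions}

Put $\Theta=\max(\vt,\vt^{-1})$. Adding a link changes $\ell$ by at most
one, and lowers it by one if the endpoints are on different loops. Hence
$\om$ lies stochastically between Poisson processes of intensities
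$\rho/\Theta$ and $\Theta\rho$ \cite{GK}.

Let $\om^\circ$ be an independent Poisson process of intensity $\rho$, and
put $\xi=(\om,\om^\circ)$. We call the links of $\xi$ \emph{switches}.
Those of $\om$ are \emph{on} and those of $\om^\circ$ are \emph{off}. Loops
ignore switches that are off. For $g\ge0$ the Mecke formula gives
\begin{equation}\label{eq:mecke}
 \int\EE\,g(\xi+l_1+\dots+l_r;\,l_1,\dots,l_r)\prod_i\rho(dl_i)
 \le\Theta^r\,\EE\sum g(\xi;\,l_1,\dots,l_r).
\end{equation}
On the left each $l_i$ is inserted in a prescribed state. The sum on the
right is over $r$-tuples of distinct switches.

A \emph{station} is a switch or a point $(v,0)$. The stations cut
$V\times S^1$ into $n+2|\xi|$ intervals. A \emph{dart} is such an interval
with a direction; in the oriented case we allow only the preferred
direction. Let $\s p$ be the dart following $p$ along its loop. Then $\s$
is a permutation, and each loop gives $j$ of its orbits. We measure
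distances along loops in steps of $\s$, and write $\Lambda(p)$ for the size
of the orbit of $p$.

Let $\cV$ be the set of the $jn$ darts ending at the points $(v,0)$. We
identify them with vertices carrying a direction. Let $\lambda$ be the
uniform probability measure on $\cV$, regarded as a measure on all darts.
An \emph{arc} is a set of elements of $\cV$ that are consecutive along one
orbit.

Every switch, on or off, has two \emph{passages} of loops through it. If
$p$ ends at a switch, there is a unique dart $\iota p$ entering the other
passage such that flipping the state of the switch exchanges $\s p$ and
$\s\iota p$. We call $\iota p$ the \emph{partner} of $p$. For $p\in\cV$ put
$\iota p=p$. Then $\iota$ is an involution.

Define a measure on pairs $(\xi,p)$ by
\[
 \MM[g]=\frac1{jn}\,\EE\sum_p g(\xi,p).
\]
Its total mass is at most $C_0=1+(\Theta+1)\beta$, and it is invariant
under $\s$ and $\iota$. Let $\xi^p$ be $\xi$ with the switch at the end of
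$p$ flipped. Given the set of switches, their states have law proportional
to $\vt^\ell$. So for $g$ vanishing on $\cV$,
\begin{equation}\label{eq:flip}
 \MM[g]=\MM\big[g(\xi^p,p)\,\vt^{\ell(\xi^p)-\ell(\xi)}\big].
\end{equation}

\subsection{Probes}

We need to bring two distant strands into contact without changing how the
loops are connected.

\begin{definition}
An \emph{$M$-bridge} from $x\in\cV$ to $y\in\cV$ is a pair $(\xi',p)$,
where $\xi'\supset\xi$ and $p$ is a dart of $\xi'$ ending at a switch. We
require that the darts of $\xi$ can be identified with darts of $\xi'$ so
that the following hold.
\begin{itemize}[leftmargin=*]
\item The orbits of $\xi'$ arise from those of $\xi$ by inserting at most
$M$ darts. These may include the darts of some vertices that carried no
switch, whose own orbits then disappear. We call such vertices
\emph{swallowed}.
\item The elements of $\cV$, and all but $M$ of the other old darts, keep
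their station and their partner.
\item Along the orbits of $\xi'$, the dart $p$ is within $M$ steps of $x$,
and $\iota p$ is within $M$ steps of $y$.
\end{itemize}
\end{definition}

\begin{definition}
For $R\ge1$ let $\mu=\mu_{n,R}$ be a random probability measure on $\cV$,
which may depend on $\xi$ and on extra randomness. Let $x,y$ be
conditionally independent samples from $\mu$. These measures are
\emph{probes} if the following hold.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item For each $R$, the total variation distance between $\EE[\mu\mid\xi]$
and $\lambda$ tends to $0$ in probability.
\item $\eps_R:=\limsup_n\EE\sup_{\text{arcs }I}|\mu(I)-\lambda(I)|$ tends
to $0$ as $R\to\infty$.
\item For each $R$ and $\eta>0$ there is $M$ with the following property.
For large $n$ there is an event $\cB$, and on it a random $M$-bridge
$(\xi',p)$ from $x$ to $y$, such that
\begin{gather*}
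 \PP(\cB^c,\ x\text{ and }y\text{ are at different vertices})\le\eta,\\
 \EE[g(\xi',p);\cB]\le M\,\MM[g]\quad\text{for all }g\ge0 .
\end{gather*}
\end{enumerate}
\end{definition}

\begin{thm}\label{thm:general}
If probes exist, then the Poisson--Dirichlet law holds.
\end{thm}

Until the end of Section~\ref{sec:PD} we assume that probes are given.
Write $\xi''=(\xi')^p$. By \eqref{eq:flip},
\begin{equation}\label{eq:ac}
 \EE[g(\xi'',p);\cB]\le\Theta M\,\MM[g]\qquad(g\ge0).
\end{equation}

Let $v_1,v_2,\dots$ be independent samples from $\lambda$, independent of
everything above. We call them \emph{ghosts}. Functions integrated against
$\MM$ may depend on them. Cutting the loops at the stations of
$v_1,\dots,v_k$ produces the \emph{cells} of level $k$. A loop that is not
cut is called \emph{idle}, as are its darts, and it counts as one cell.

Put $\alpha_k=\limsup_n\EE\max_c\lambda(c)$, the maximum being over cells.
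Divide each cycle into blocks of $\lceil\delta n\rceil$ consecutive
vertices and a shorter remainder. There are at most $1/\delta$ blocks, and
a cell with more than $3\lceil\delta n\rceil$ vertices contains a block
without ghosts. So $\alpha_k\le3\delta+\delta^{-1}e^{-\delta k}$, and
$\alpha_k\to0$. A cell meets $\cV$ in at most two arcs, whence
\begin{equation}\label{eq:cell}
 \limsup_n\EE\max_c\mu(c)\le\alpha_k+2\eps_R .
\end{equation}
This also bounds the limiting probability that $x$ and $y$ lie in the same
cell.

\subsection{Averages along loops}

For a function $f=f_n$ of $\xi$, the ghosts and a dart, let
\[
 A_T^\pm f(p)=\frac1T\sum_{i=1}^Tf(\s^{\pm i}p).
\]
The operators $A_T^+$ and $A_T^-$ are adjoint in $L^2(\MM)$.

\begin{lemma}\label{lem:erg}
Let $|f|\le1$. Along a subsequence, for all four choices of signs,
\[
 \lim_{T,T'\to\infty}\lim_n\MM\big[(A_T^\pm f-A_{T'}^\pm f)^2\big]=0,
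 \qquad
 \lim_{T\to\infty}\lim_n\MM\big[(A_T^+f)^2-fA_T^+f\big]=0 .
\]
\end{lemma}

\begin{proof}
Composition with $\s$ is unitary on $L^2(\MM)$. Choose a subsequence along
which the spectral measures of $f$ converge weakly on the unit circle. The
multipliers $T^{-1}\sum_{i\le T}z^{\pm i}$ are continuous and bounded by
$1$, and they converge pointwise to the indicator of $z=1$. Apply dominated
convergence to the limiting measure.
\end{proof}

We will use this for countably many $f$, none depending on $T$, and take a
diagonal subsequence. We write $U\approx U'$ if $U-U'\to0$ in probability
as first $n\to\infty$ and then $T\to\infty$, with all other parameters
fixed. For example, $A_T^+f(x)\approx A_T^-f(x)$ by (P1).

Apply the lemma first to $\one_\cV$. We can then fix $K=K(n)\to\infty$,
with $K\le\log n$, growing so slowly that $w^\pm:=A_K^\pm\one_\cV$ satisfy
\begin{equation}\label{eq:w}
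 \lim_{T\to\infty}\limsup_n\MM\big[|w^\pm-A_T^\pm\one_\cV|\big]=0
\end{equation}
for all choices of signs. We may take $K$ below any prescribed sequence
tending to infinity. Write $w=w^-$. Among any $K$ consecutive darts, at
most $\delta K+1$ belong to $\cV$ and have $w\le\delta$, as one sees by
looking at the last such dart. Integrating against $\MM$ gives
\begin{equation}\label{eq:wpos}
 \limsup_n\PP(w(x)\le\delta)\le C_0\delta .
\end{equation}

A dart $p$ is \emph{long} if $\Lambda(p)>K$. A switch is \emph{far} if each
of the four strands leaving it makes more than $K$ steps before returning
to it; we then also call the darts ending there far. Flipping a far switch
keeps it far. It changes neither the set of long darts nor $w(p)$ for the
darts $p$ ending there.

Let $\cE$ be the event that $x$ and $y$ are long and lie in different cells
of level $k$. We always discard the event that one of $v_1,\dots,v_k$ is
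swallowed, or lies on a loop within $2K$ steps of $x$ or $y$. Its
probability is $o(1)$. On $\cE\cap\cB$ the switch at $p$ is then far.

\begin{lemma}[Junction]\label{lem:junction}
Let $|f|\le1$, and write $f''$ for $f$ evaluated in $\xi''$. On
$\cE\cap\cB$,
\[
 \frac1T\sum_{i=1}^Tf''(\s^{-i}x)\approx\frac1T\sum_{i=1}^Tf''(\s^iy),
\]
where $\s$ is the successor map of the original configuration $\xi$.
\end{lemma}

\begin{proof}
By \eqref{eq:ac} and Lemma~\ref{lem:erg}, on $\cB$ we have
$A_T^-f(\xi'',p)\approx A_T^+f(\xi'',p)$, where the averages follow the
orbits of $\xi''$. The switch at $p$ is far. So the $T$ darts before $p$ in
$\xi''$ are those before $p$ in $\xi'$, and the $T$ darts after $p$ in
$\xi''$ are those after $\iota p$ in $\xi'$. With $O(M)$ exceptions these
are the darts $\s^{-i}x$ and $\s^iy$, respectively.
\end{proof}

\section{Large cycles}\label{sec:large}

The goal of this section is to show that almost all long loops are
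macroscopic.

\begin{proposition}\label{prop:large}
For $x$ with law $\lambda$,
\[
 \lim_{k\to\infty}\limsup_n\PP(x\text{ is long and idle at level }k)=0 .
\]
\end{proposition}

A cycle with at most $\eps n$ vertices is idle with probability at least
$1-k\eps$. Hence the proposition gives
\begin{equation}\label{eq:nomeso}
 \lim_{\eps\to0}\limsup_n\PP(x\text{ is long},\ |\cC(x)|\le\eps n)=0 .
\end{equation}
Cycles with more than $K$ vertices are long, and $K$ may grow arbitrarily
slowly. So part (a) of Definition~\ref{def:PD} follows.

We first bound the contacts of a strand with its own past. For a dart $q$
ending at a switch, let $\tau(q)$ be the least $i\ge1$ such that $\s^{-i}q$
ends at the same switch. Call $\s^{-1}q,\dots,\s^{-\tau(q)}q$ the
\emph{trace} of $q$. Put $f_k(q)=1$ if
\begin{itemize}[leftmargin=*]
\item $\tau(q)>K$,
\item the trace meets none of the stations of $v_1,\dots,v_k$, and
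\item either $q$ is not idle or $\tau(q)\le\Lambda(q)/2$.
\end{itemize}
Put $f_k=0$ at all other darts. If $f_k(q)=1$, the trace of $q$ ends in the
passage of $\iota q$.

\begin{lemma}\label{lem:self}
$\lim_{k\to\infty}\limsup_n\MM[f_kw^\pm]=0$.
\end{lemma}

\begin{proof}
Write $f=f_k$. Let $\rk(x)=\Lambda(x)$ if $x$ is idle, and $\rk(x)=\infty$
otherwise. Work on $\cE\cap\cB\cap\{\rk(y)\le\rk(x)\}$ with $n$ large. We
claim that for all but $O(M)$ values of $i\le T$,
\begin{align}
 f(\s^{-i}x)=1&\ \Longrightarrow\ f''(\s^{-i}x)=1,\label{eq:back}\\
 f''(\s^iy)=1&\ \Longrightarrow\ \iota\s^iy\text{ lies in the cell of }x.
 \label{eq:fwd}
\end{align}

Suppose first that $x$ is not idle. In \eqref{eq:back} the trace stays
between $x$ and the ghost behind $x$. Passing to $\xi''$ can only insert
darts into it, and that ghost remains on the same loop. In \eqref{eq:fwd}
the trace is longer than $K$, so it passes the flipped switch and continues
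into the past of $x$. It ends before reaching a ghost, hence in the cell of
$x$.

Suppose now that $x$ is idle. Then so is $y$, and
$K<\Lambda(y)\le\Lambda(x)$. The two loops are merged in $\xi''$. In
\eqref{eq:back} the trace has at most $\Lambda(x)/2$ darts, so it does not
reach the flipped switch. In $\xi''$ it has at most
$\Lambda(x)/2+M\le(\Lambda(x)+\Lambda(y))/2$ darts, as required. In
\eqref{eq:fwd} the trace again passes into the loop of $x$. If it went all
the way round that loop, then for $i>3M$ it would cover more than half of
the merged loop. So it ends on the loop of $x$. This proves the claim.

Let $b$ be the fraction of $i\le T$ for which $\iota\s^iy$ lies in the cell
of $x$. By the claim and Lemma~\ref{lem:junction}, on our event
$A_T^-f(x)\le b$ up to an error $\approx0$. Averaging over $x$ first gives
$\EE b\le\EE\max_c\mu(c)$. Since $\eta$ in (P3) is arbitrary,
\eqref{eq:cell} yields
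\[
 \limsup_T\limsup_n\EE\big[A_T^-f(x)\,\psi(x)\big]\le2(\alpha_k+2\eps_R),
 \quad
 \psi(x):=\mu\{y\text{ long}:\rk(y)\le\rk(x)\}.
\]
For $\delta>0$ we have $\mu\{x\text{ long}:\psi(x)\le\delta\}\le\delta$.
Also $A_T^-f(x)=0$ unless $x$ is long. Therefore
\[
 \limsup_T\limsup_n\EE[A_T^-f(x)]\le\delta+2(\alpha_k+2\eps_R)/\delta .
\]
By (P1), $\EE[A_T^-f(x)]=\MM[fA_T^+\one_\cV]+o(1)$. Use \eqref{eq:w}, and
let $R\to\infty$, $k\to\infty$ and $\delta\to0$ in this order.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Suppose that $\cE\cap\cB$ occurs, that $x$ is idle, and that
$w(x),w(y)>\delta$. In $\xi''$ the trace of $p$ goes once round the former
loop of $x$. If $y$ is not idle, then $f_k''(p)=1$. If $y$ is idle, then
$f_k''=1$ at whichever of $p,\iota p$ lies on the shorter loop of $\xi'$.
In both cases $f_k''w''\ge\delta/2$ at $p$ or at $\iota p$. By
\eqref{eq:ac} and \eqref{eq:wpos},
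\[
 \PP(\cE,\ x\text{ idle})\le\eta+2C_0\delta
 +4\Theta M\delta^{-1}\MM[f_kw]+o(1).
\]
The constant $M$ does not depend on $k$. Let $n\to\infty$, then
$k\to\infty$, then $\eta,\delta\to0$. Lemma~\ref{lem:self} and
\eqref{eq:cell} give
\[
 \limsup_k\limsup_n\PP(x\text{ and }y\text{ are long and idle})\le2\eps_R .
\]
By Jensen's inequality this probability is at least
$\PP(x\text{ is long and idle})^2$. Now use (P1) and let $R\to\infty$.
\end{proof}

\section{Poisson--Dirichlet limit}\label{sec:PD}

In this section we prove Theorem~\ref{thm:general}. The main step is to
show that the two passages through a far switch are placed on the long
loops like two independent samples.

\subsection{Contacts}

Define a symmetric measure on pairs of darts by
\[
 \kappa=\frac1{jn}\sum_{p\text{ far}}w(p)\,w(\iota p)\,\delta_{(p,\iota p)},
\]
and let $\gamma_n$ be its total mass. Then $\EE\gamma_n\le C_0$. Let
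$\lambda_n$ be the restriction of $\lambda$ to long darts, and let $\fm_n$
be its total mass. Flipping one switch changes $\gamma_n$ by $O(K/n)$, and
building an $M$-bridge changes it by $O(MK/n)$. A tuple of darts is
\emph{generic} at level $k$ if its entries lie in different cells, none of
them idle.

\begin{lemma}\label{lem:generic}
$\lim_{k\to\infty}\limsup_n
\EE\,\kappa(\text{pairs that are not generic at level }k)=0$.
\end{lemma}

\begin{proof}
Since $w$ is an average of $\one_\cV$ along orbits, the pairs with an idle
entry have mass at most $2\lambda_n(\text{idle darts})$.
Proposition~\ref{prop:large} deals with these.

Now let $p$ be far, with $p$ and $\iota p$ in the same non-idle cell. If
the passage of $\iota p$ is behind $p$ in this cell, then $f_k(p)=1$.
Otherwise it is ahead. In the oriented case we then have $f_k(\iota p)=1$.
In the other case $f_k(\bar p)=1$ and $w(p)=w^+(\bar p)$, where $\bar p$
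enters the passage of $p$ from the opposite side. So these pairs have
expected mass at most $2\MM[f_k(w^-+w^+)]$, and Lemma~\ref{lem:self}
applies.
\end{proof}

An \emph{oriented cell} is the set of darts running through a non-idle cell
in one direction. There are at most $jk$ of them. We label each by the
ghost at which it begins and the side on which it leaves that ghost.

\begin{lemma}\label{lem:three}
Fix $k$ and the labels of three oriented cells $c,e,c'$. On the event that
they belong to three different cells,
\[
 \lambda(e)\,\kappa(c\times c')-\lambda(c)\,\kappa(e\times c')\to0
 \quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
We work on this event throughout. For $q$ ending at a switch let
$g(q)=w(\iota q)\one\{\iota q\in c'\}$, and put $g=0$ on $\cV$. Suppose
that $x\in c$ and $y\in e$. The probability that this happens and $x$ or
$y$ is not long is $o(1)$. The flip takes place outside $c'$ and more than
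$K$ steps from its ends. Hence $g''=g+O(M/K)$ at all but $O(M)$ old darts.
Lemmas \ref{lem:junction} and \ref{lem:erg} give, as $\eta$ is arbitrary,
\[
 \one_c(x)\one_e(y)\,A_T^+g(x)\approx\one_c(x)\one_e(y)\,A_T^+g(y).
\]

Take conditional expectations given $\xi$ and the ghosts. On the left,
averaging over $y$ gives a factor $\mu(e)$, which by (P2) may be replaced
by $\lambda(e)$ at an $L^1$ cost of $\eps_R+o(1)$. By (P1) the left side
then becomes $\lambda(e)\,\lambda(\one_cA_T^+g)$. Moreover, by
\eqref{eq:w},
\[
 \lambda(\one_cA_T^+g)=\frac1{jn}\sum_{q\in c}g(q)\,A_T^-\one_\cV(q)+O(T/n)
 \approx\frac1{jn}\sum_{q\in c}g(q)\,w(q).
\]
The last expression is $\kappa(c\times c')+O(kK/n)$, since a switch between
two different non-idle cells is far unless it is within $K$ steps of a
ghost. Treat the right side in the same way and let $R\to\infty$.
\end{proof}

Take darts $q_1,\dots,q_r$ entering distinct passages, and cut the loops at
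these passages. Each cut has an incoming and an outgoing side. The
\emph{pattern} of $(q_1,\dots,q_r)$ is the matching of these $2r$ labelled
sides by the resulting pieces of loops. For a pattern $\pi$ on $k+2$
labels, write $\kappa(\pi)$ and $\lambda_n^2(\pi)$ for the masses, under
$\kappa$ and $\lambda_n\otimes\lambda_n$, of the set of pairs $(s,t)$ such
that $(v_1,\dots,v_k,s,t)$ has pattern $\pi$.

\begin{proposition}\label{prop:flat}
For every $k\ge0$ and every $\pi$,
$\ \fm_n^2\,\kappa(\pi)-\gamma_n\,\lambda_n^2(\pi)\to0$ in probability.
\end{proposition}

\begin{proof}
Work at a level $k'\ge k$. Let $c,c',e,e'$ be oriented cells belonging to
four different cells. Two applications of Lemma~\ref{lem:three} and the
symmetry of $\kappa$ give
\[
 \kappa(c\times c')\,\lambda_n(e)\lambda_n(e')
 -\lambda_n(c)\lambda_n(c')\,\kappa(e\times e')\to0 .
\]
We replaced $\lambda$ by $\lambda_n$ here, as they differ by at most $K/n$
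on an oriented cell. For $(s,t)\in c\times c'$, with neither entry at a
ghost, the pattern of $(v_1,\dots,v_k,s,t)$ depends only on $c$ and $c'$.
Sum over the boundedly many quadruples for which this pattern is $\pi$. The
two sums differ from $\fm_n^2\kappa(\pi)$ and $\gamma_n\lambda_n^2(\pi)$ by
at most $o(1)$ plus the mass of non-generic quadruples under
$\kappa\otimes\lambda_n\otimes\lambda_n$. That mass is at most
\[
 \kappa(\text{non-generic pairs})
 +\gamma_n\big(2\lambda_n(\text{idle darts})+5\max_c\lambda(c)\big).
\]
It is small in probability for large $k'$, by Lemma~\ref{lem:generic},
Proposition~\ref{prop:large} and $\alpha_{k'}\to0$.
\end{proof}

\begin{lemma}\label{lem:gamma}
$\lim_{u\to0}\limsup_n\EE[\fm_n^2;\ \gamma_n\le u]=0$.
\end{lemma}

\begin{proof}
Suppose that $\cE\cap\cB$ occurs, $w(x),w(y)>\delta$ and $\gamma_n\le u$.
In $\xi'$ the dart $p$ is then far, $w(p)w(\iota p)\ge\delta^2/2$, and
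$\gamma_n\le2u$. By (P3) this has probability at most
$2M\delta^{-2}\EE[\gamma_n;\gamma_n\le2u]\le4M\delta^{-2}u$. Let $u\to0$,
then $\eta,\delta\to0$. By \eqref{eq:wpos} and \eqref{eq:cell},
\[
 \limsup_{u\to0}\limsup_n
 \EE\big[\mu(\text{long darts})^2;\ \gamma_n\le u\big]\le\alpha_k+2\eps_R .
\]
Apply Jensen's inequality conditionally on $\xi$, use (P1), and let
$k,R\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

It remains to prove part (b) of Definition~\ref{def:PD}. Pass to a
subsequence along which $(\fm_n,\gamma_n,\fX)$ converges in distribution,
say to $(\fm,\gamma,(Y_i)_{i\ge1})$. By \eqref{eq:nomeso},
$\sum_iY_i=\fm$. By Lemma~\ref{lem:gamma}, $\gamma>0$ almost surely on
$\{\fm>0\}$.

Let $\pi$ be a pattern on $k\ge2$ labels in which the last two labels lie
on different loops. Let $\pi^*$ be obtained by exchanging their outgoing
sides, which merges these loops. Flipping the switch at $p$ acts in exactly
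this way on the pattern of $(v_1,\dots,v_{k-2},p,\iota p)$, and lowers
$\ell$ by one. Let $\mathcal L$ be the event that $v_1,\dots,v_{k-2}$ are
long, and let $h$ be continuous with compact support. Flipping a far switch
at $p$ preserves $\mathcal L$, $\fm_n$ and $w(p)w(\iota p)$, and changes
$\gamma_n$ by $o(1)$. So \eqref{eq:flip} gives
\[
 \EE\big[h(\fm_n,\gamma_n)\,\fm_n^2\,
 \big(\kappa(\pi^*)-\vt^{-1}\kappa(\pi)\big);\ \mathcal L\big]\to0 .
\]
Let $P_\pi$ be the conditional probability, given $\xi$, that
$v_1,\dots,v_k$ are long and have pattern $\pi$. By
Proposition~\ref{prop:flat},
\begin{equation}\label{eq:ward}
 \EE\big[h(\fm_n,\gamma_n)\,\gamma_n\,(P_{\pi^*}-\vt^{-1}P_\pi)\big]\to0 .
\end{equation}

A pattern induces a partition $\Pi$ of $\{1,\dots,k\}$ according to loops.
If $\Pi$ has block sizes $k_1,\dots,k_r$, it arises from
\[
 N_\Pi=j^{k-r}\prod_{a=1}^r(k_a-1)!
\]
patterns. These all have the same value of $P_\pi$, because the ghosts are
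exchangeable and, when $j=2$, have independent uniform directions. By
\eqref{eq:nomeso}, $N_\Pi P_\pi$ converges jointly with the other variables
to
\[
 q_\Pi=\sum_{i_1,\dots,i_r\text{ distinct}}Y_{i_1}^{k_1}\cdots Y_{i_r}^{k_r}.
\]
Suppose that $\Pi^*$ arises from $\Pi$ by merging two blocks. After
relabelling we may apply \eqref{eq:ward}. Since $h$ is arbitrary,
\[
 \frac{\EE[q_\Pi\mid\fm,\gamma]}{N_\Pi}
 =\vt\,\frac{\EE[q_{\Pi^*}\mid\fm,\gamma]}{N_{\Pi^*}}
 \qquad\text{on }\{\gamma>0\}.
\]
Thus, as a function of $\Pi$, the expectation $\EE[q_\Pi\mid\fm,\gamma]$ is
proportional to $\vt^rN_\Pi$, that is, to $\theta^r\prod_a(k_a-1)!$. Also
$\sum_\Pi q_\Pi=\fm^k$. So, given $(\fm,\gamma)$ with $\fm>0$, independent
sampling from $(Y_i/\fm)$ produces partitions obeying the Ewens formula
with parameter $\theta$, for every $k$. By Kingman's correspondence
\cite[Chapters 2 and 3]{Pi}, the conditional law of $(Y_i/\fm)$ is
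$\PD(\theta)$.\qed

\section{Construction of probes}\label{sec:probes}

We now construct probes on expanders and on tori. After passing to a
subsequence, the degree $D$ is constant or tends to infinity.

\subsection{Bridges in bounded degree}\label{sec:bounded}

\begin{lemma}\label{lem:bridge}
Let $D$ be constant, and assume that $\nu>0$ or that $G_n$ is an even torus
of dimension $d\ge3$. Suppose that $(x,y)$ is independent of $\xi$, that
$x$ has law $\lambda$, and that the graph distance from $x$ to $y$ is
bounded in terms of $R$. Then \textup{(P3)} holds.
\end{lemma}

\begin{proof}
We will insert boundedly many switches within a bounded distance of $x$.
Their phases are the order statistics of uniform points in an interval of
fixed length. We include in $\cB$ the requirement that $\xi$ has boundedly
many switches in this neighbourhood. Given $(\xi',p)$, there are then
boundedly many possibilities for $x$ and for the inserted switches. So
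\eqref{eq:mecke} gives the second inequality in (P3). By stochastic
domination, each requirement that we place on $\xi$ can be met with
probability as close to $1$ as we wish.

\emph{The case $\nu>0$.} Let $u_0,\dots,u_r$ be a shortest path from $x$ to
$y$. We require that its vertices carry no switch during a short interval
$[0,t]$. At increasing phases in $(0,t)$, insert crosses that are on at
$u_0u_1,\dots,u_{r-2}u_{r-1}$. Then insert a switch that is off at
$u_{r-1}u_r$, and then the same crosses in reverse order. The crosses carry
the strand of $x$ to $u_{r-1}$, and afterwards return every strand to its
place. The middle switch is a cross if $x$ and $y$ have the same direction,
and a bar otherwise; the latter occurs only if $\nu<1$. Let $p$ be the dart
entering this switch along the orbit of $x$.

\emph{The case $\nu=0$.} We first require that $x$ and $y$ carry no switch
during a short interval $[0,t]$. Next we require that a large box around
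them contains a bar that is on, at a phase $\varphi<t/2$ and on an edge
$e_0$ avoiding $x$ and $y$. Finally we require that no switch touches the
box during $(\varphi,\varphi+t')$, for a small $t'<t/2$. All insertions are
made in this last interval.

Suppose that a bar on $ab$ is followed by a bar on $bc$, with $c\ne a$. The
strand arriving from below at $c$ goes up, crosses to $b$, goes down,
crosses to $a$ and continues upwards. So it moves from $c$ to $a$, and
between the two bars it occupies all of $a,b,c$. The strands at other
vertices are unaffected. A further bar on $ab$ undoes the move; this is the
Temperley--Lieb relation. Consequently, if consecutive edges in
$e_0,\dots,e_r$ share exactly one vertex, inserting bars on
$e_1,\dots,e_r,e_{r-1},\dots,e_0$ does not change how the loops are
connected. We identify the upper passage of the old bar with that of the
last new one.

Choose a self-avoiding path $u_0,\dots,u_{2s}$ in the box, with $s\ge1$. It
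should start at $x$, avoid $y$, and have one of its last two vertices
adjacent to $y$. The box stays connected when two vertices are removed. So
we can lead the sequence $(e_i)$ to the edge $u_1u_2$ while avoiding $u_0$
and $y$. Taking $u_0u_1$ next moves the strand of $x$ to $u_2$. Repeat this
until the strand reaches $u_{2s}$. Between the two bars of the last move,
it occupies a neighbour of $y$. There we insert a bar that is off, joining
this neighbour to $y$, and define $p$ as before. The directions agree
because the model is oriented.
\end{proof}

\subsection{Expanders}\label{sec:exp}

Let $Q$ be the following symmetric Markov kernel on $\cV$. Move to a
uniform neighbour, choose a mark, which is a cross with probability $\nu$,
and reverse the direction if it is a bar. In the oriented case $Q$ is
simple random walk. Otherwise its spectrum consists of the eigenvalues of
simple random walk and their multiples by $2\nu-1$. Under the hypotheses of
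Theorem~\ref{thm:exp}, $Q$ therefore has a uniform spectral gap below $1$.
With norms taken with respect to $\lambda$, the kernel
$P_R=\frac12(Q^R+Q^{R+1})$ satisfies
\begin{equation}\label{eq:gap}
 \|P_Rf-\lambda(f)\|_2\le\zeta_R\|f\|_2,\qquad\zeta_R\to0,
\end{equation}
uniformly in $n$.

To prove (P2) it is enough to show that
\begin{equation}\label{eq:sets}
 \lim_{R\to\infty}\limsup_n\EE\max_{A\subset\cV}
 \EE\big[|\mu(A)-\lambda(A)|\,\big|\,\xi\big]=0 .
\end{equation}
Indeed, list $\cV$ orbit by orbit. Every arc is a union of at most two
intervals of this list. By monotonicity, the discrepancy over all initial
segments exceeds that over $O(1/\delta)$ equally spaced ones by at most
$\delta$.

If $D$ is constant, take $z$ with law $\lambda$, independent of $\xi$, and
put $\mu=P_R(z,\cdot)$. Then (P1) is clear, \eqref{eq:sets} follows from
\eqref{eq:gap}, and (P3) is Lemma~\ref{lem:bridge}.

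Now let $D\to\infty$. Two links on the same edge are then rare, so we build
bridges through isolated vertices instead. Couple $\xi$ with a Poisson
process of intensity $(\Theta+1)\rho$ that contains all switches. Let
$W\subset\cV$ consist of the darts at vertices that meet no link of this
process. Each element of $\cV$ lies in $W$ with probability
$\varrho=e^{-(\Theta+1)\beta}$.

\begin{lemma}\label{lem:W}
$\sup_{|f|,|g|\le1}\big|\lambda\big((\one_W-\varrho)\,Qf\,Qg\big)\big|\to0$
in probability.
\end{lemma}

\begin{proof}
Fix $\delta>0$. For given $f,g$, one link changes the quantity by at most
$2/n$. Conditioning on the number of links and using Azuma's inequality, it
exceeds $\delta$ with probability at most $2e^{-c(\delta)n}$. Since
$\operatorname{Tr}Q^2\le2n/D$, only $o(n)$ eigenvalues of $Q$ lie outside
$[-\delta,\delta]$. Hence $\{Qf:|f|\le1\}$ has an $O(\delta)$-net in
$L^2(\lambda)$ consisting of $e^{o(n)}$ of its own elements. Take a union
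bound over pairs from the net.
\end{proof}

Put $Q_r=Q(\varrho^{-1}\one_WQ)^{r-1}$. This kernel counts only paths whose
interior lies in $W$. By duality, the lemma says that
$\|Q_2f-Q^2f\|_1\to0$ uniformly in $|f|\le1$. By induction the same holds
for $\|Q_rf-Q^rf\|_1$, for each fixed $r$.

Let $z$ be uniform in $W$, and let $\mu$ be
$\frac12(Q_R+Q_{R+1})(z,\cdot)$ normalized to a probability measure. Put
$\mu=\lambda$ if this is impossible. Since $\lambda(W)\to\varrho$, the
normalizing constant tends to $1$ in probability. Furthermore, the average
over $z$ of $|\mu(f)-P_Rf(z)|$ tends to $0$ in probability, uniformly in
$|f|\le1$. So (P1) follows from Lemma~\ref{lem:W} with $g=1$, and
\eqref{eq:sets} follows from \eqref{eq:gap}.

For (P3), sample $x$ and $y$ together with their marked paths from $z$.
Concatenating gives a marked path $u_0,\dots,u_r$ from $x$ to $y$, with
$r\le2R+2$ and interior in $W$. Let $\cB$ be the event that
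\begin{itemize}[leftmargin=*]
\item the path is self-avoiding,
\item the normalizing constant is at least $\frac12$, and
$\lambda(W)\ge\varrho/2$,
\item the vertices of $x$ and $y$ carry no switch during $[0,t]$.
\end{itemize}
Then $\PP(\cB^c)\le O(t)+o(1)$. On each edge of the path insert a switch
with the given mark and a uniform phase in $(0,t)$. The last one is off and
the others are on. The strand of $x$ swallows the interior vertices and
traverses each in the direction prescribed by the path. Taking $p$ at the
last switch, we obtain a bridge.

On $\cB$, the conditional law of the inserted switches is bounded by a
constant times $n^{-1}\rho^{\otimes r}$. In $\xi'$ each interior vertex
carries exactly two switches, so $(\xi',p)$ and $r$ determine the path. The
second inequality in (P3) now follows from \eqref{eq:mecke}.

By Theorem~\ref{thm:general}, the Poisson--Dirichlet law holds in
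Theorem~\ref{thm:exp}, and in particular on the complete graph. The
statements about $\fm$ are proved in Section~\ref{sec:complete}.

\subsection{Tori}\label{sec:tori}

We prove Theorem~\ref{thm:torus}. Let $z$ be a uniform vertex, independent
of $\xi$. Let $\mu$ be uniform on the elements of $\cV$ in the box
$z+\{1,\dots,R\}^d$. Then (P1) is clear and (P3) is
Lemma~\ref{lem:bridge}. Put
\[
 a(v)=R^{-d}\one\{v\in z+\{1,\dots,R\}^d\}-n^{-1},
 \qquad a(A)=\sum_{v\in A}a(v).
\]
The bracket in \eqref{eq:F} equals $\EE\sum_\cC a(\cC)^2$, the sum being
over cycles. Property (P2) says that $\sup_I|a(I)|$ is small, where $I$
ranges over sets of consecutive vertices of a cycle.

We use the spin representation of \cite[Sections 2 and 3]{U}. On
$\bigotimes_v\mathbb C^\vt$ let
\[
 H=-\frac\beta D\sum_{uv\in E}\big(\nu\mathsf T_{uv}
 +(1-\nu)\mathsf B_{uv}-1\big),
\]
where $\mathsf T|\alpha,\alpha'\rangle=|\alpha',\alpha\rangle$ and
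$\mathsf B=\sum_{\alpha,\alpha'}
|\alpha,\alpha\rangle\langle\alpha',\alpha'|$. Then $e^{-H}$ is the
$\PP_\beta$-expectation of the ordered product of these operators over the
links. Traces therefore become sums over colourings of the loops by
$1,\dots,\vt$. Write
$\langle\,\cdot\,\rangle=\operatorname{Tr}(\,\cdot\,e^{-H})/Z_n(\beta)$,
and put
\[
 \mathsf s=|1\rangle\langle1|-|2\rangle\langle2|,\qquad
 \phi=|1\rangle\langle2|+|2\rangle\langle1|,\qquad
 \mathsf O=\sum_va(v)\,\mathsf s_v .
\]
Then $\|\mathsf O\|\le2$ and
$\langle\mathsf O^2\rangle=\frac2\vt\EE\sum_\cC a(\cC)^2$.

\begin{lemma}
Condition \eqref{eq:F} implies \textup{(P2)}.
\end{lemma}

\begin{proof}
Let $u\ne v$. In $\langle\phi_u\phi_v\mathsf O^2\rangle$ the colour must
change between $1$ and $2$ at $(u,0)$ and at $(v,0)$, and nowhere else.
This forces $u\lra v$. Their loop then has two colourings, which divide the
cycle into complementary arcs $I,I'$ with ends at $u$ and $v$. The other
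loops add independent centred terms to $\mathsf O$. By this and the
Cauchy--Schwarz inequality,
\[
 \frac2\vt\,\EE\big[(a(I)-a(I'))^2;\ u\lra v\big]
 \le\langle\phi_u\phi_v\mathsf O^2\rangle
 \le\langle\mathsf O^4\rangle^{1/2}\le2\langle\mathsf O^2\rangle^{1/2}.
\]
Also $a(I)+a(I')=a(\cC(u))$, and each endpoint contributes at most
$R^{-d}$. Hence
\begin{equation}\label{eq:arcs}
 \lim_{R\to\infty}\limsup_L\max_{u\ne v}
 \EE\big[a(I)^2+a(I')^2;\ u\lra v\big]=0,
\end{equation}
whether or not the endpoints are included in the arcs.

Suppose that $|a(\cC)|\le\delta$ for all cycles, but $|a(I)|\ge5\delta$ for
some arc $I$. Replacing $I$ by its complement in its cycle if necessary, we
have $a(I)\le-4\delta$. Since $a(v)\ge-1/n$, the arc has at least
$4\delta n$ vertices. Removing up to $\delta n$ vertices from each end
leaves an arc with $a\le-2\delta$. Thus at least $\delta^2n^2$ pairs
$(u,v)$ bound such an arc. By \eqref{eq:arcs} and Markov's inequality, this
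has vanishing probability as $L\to\infty$ and then $R\to\infty$. By
\eqref{eq:F}, so does the event $\max_\cC|a(\cC)|>\delta$.
\end{proof}

It remains to check \eqref{eq:F} for $\nu\le\frac12$. Let $g(v,t)$ be the
probability that $(0,0)$ and $(v,t)$ lie on the same loop, and let
$\hat g(\mathbf k,t)$ be its Fourier transform in $v$. We use the infrared
bound of \cite[Sections 5 and 6]{U}, which builds on \cite{DLS}. It states
that for $\nu\in[0,\frac12]$, integer $\vt\ge2$ and even $L$,
\[
 \int_0^1\hat g(\mathbf k,t)\,dt\le
 \frac{C}{\sum_{i=1}^d(1-\cos\mathbf k_i)}\qquad(\mathbf k\ne0),
\]
with $C$ independent of $L$.

Let $F(t)=\sum_{u,v}a(u)a(v)g(v-u,t)$, so that $F(0)$ is the bracket in
\eqref{eq:F}. We have $F(t)\ge0$, since it is a positive multiple of
$\operatorname{Tr}(\mathsf Oe^{-tH}\mathsf Oe^{-(1-t)H})$. Also
$|g(v,t)-g(v,0)|$ is at most the probability of a link at $v$ during
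$[0,t]$, so $|F(t)-F(0)|\le4\Theta\beta t$. As $F(0)\le4$, it follows that
\[
 F(0)^2\le C'\int_0^1F(t)\,dt\le\frac{C''}n\sum_{\mathbf k\ne0}
 \frac{|\hat a(\mathbf k)|^2}{\sum_i(1-\cos\mathbf k_i)} .
\]
For $\mathbf k\ne0$, $\hat a$ is the Fourier transform of the uniform
measure on a box of side $R$. It is bounded by $1$ and tends to $0$ as
$R\to\infty$. For $d\ge3$ the right side converges to an integral as
$L\to\infty$, and this integral tends to $0$ as $R\to\infty$ by dominated
convergence. This proves \eqref{eq:F} and Theorem~\ref{thm:torus}.\qed

\subsection{Proof of Corollary~\ref{cor:ferro}}\label{sec:ferro}

For $\vt=2$ and $\nu=1$, $\langle\,\cdot\,\rangle$ is the Gibbs state of
the spin-$\frac12$ Heisenberg ferromagnet. Let $m_*$ be the right
derivative of its pressure at zero field. Theorem 1.1 of \cite{OAI} states
that for $d=3$ and large $\beta$ we have $m_*>0$ and, as $L\to\infty$
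through even values,
\begin{equation}\label{eq:sphere}
 \frac1{n^2}\sum_{u,v}\langle\vec S_u\cdot\vec S_v\rangle\to m_*^2,\qquad
 \Big\langle\exp\Big(\frac tn\sum_vS^3_v\Big)\Big\rangle
 \to\frac{\sinh(m_*t)}{m_*t}.
\end{equation}

Pass to a subsequence along which the Gibbs states converge. The limit is a
translation-invariant equilibrium state, hence a mixture of ergodic ones.
Each of these is tangent to the pressure, so its magnetization has length
at most $m_*$; see \cite{Is} for these standard facts. By the mean ergodic
theorem, the average of $\vec S_u\cdot\vec S_v$ over
$u,v\in\{1,\dots,R\}^3$ in the limit state tends, as $R\to\infty$, to a
number at most $m_*^2$. Now
$\langle\vec S_u\cdot\vec S_v\rangle=\frac34\PP(u\lra v)$, and the bracket
in \eqref{eq:F} is nonnegative. So \eqref{eq:sphere} gives \eqref{eq:F}
along the subsequence, and the Poisson--Dirichlet law holds.

The second expectation in \eqref{eq:sphere} equals
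$\EE\prod_i\cosh(tX_i/2)$. The sum of the parts of a $\PD(2)$ sample with
independent fair signs is uniform on $[-1,1]$. Hence
\[
 \EE\,\frac{\sinh(\fm t/2)}{\fm t/2}=\frac{\sinh(m_*t)}{m_*t}
 \qquad\text{for all }t .
\]
Comparing the coefficients of $t^2$ and $t^4$ gives $\fm=2m_*$.\qed

\section{The mass of the large cycles}\label{sec:complete}

In this section we complete the proofs of Theorems \ref{thm:complete} and
\ref{thm:exp} by identifying $\fm$. We regard $\om$ as a multigraph on $V$,
with $\cc(\om)$ components. A component that is a tree carries exactly one
loop, since each of its links merges two loops. Conversely, if the links
traversed by a loop form a tree, the loop covers all the circles of that
tree, and the tree is a whole component. So every loop in any other
component traverses a circuit of $\om$, possibly of length two.

This settles the case $\vt=1$, $D\to\infty$. Let $K$ grow slowly enough
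that a typical vertex has no circuit within distance $K$. Apart from $o(n)$
vertices, those that are not long then lie in tree components with at most
$K$ vertices. By \eqref{eq:nomeso}, only $o(n)$ vertices of such components
are long. For slowly growing $K$, the usual Poisson branching approximation
shows that these components contain a fraction $1-m(\beta)+o(1)$ of the
vertices, in probability. Hence $\fm=m(\beta)$, which proves
Theorem~\ref{thm:exp}.

From now on $G_n$ is the complete graph and $\vt\ne1$. We assume that
$\vt\le2$ or $\beta\ne\beta_c$.

\subsection{The number of links}

Put $\Psi(\beta)=\frac\beta{2\vt}\big(1+(\vt-1)m(\beta)^2\big)$. We use the
following result of Bollob\'as, Grimmett and Janson \cite{BGJ}; see also
\cite[Chapter 10]{Gr}. Consider the random-cluster model on the complete
graph with edge parameter $\beta/n$ and cluster weight $\vt>0$. For
$\beta\ne\beta_c$, the number of edges divided by $n$ converges in
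probability to $\Psi(\beta)$. The function $m$ is continuous, except at
$\beta_c$ when $\vt>2$.

\begin{lemma}\label{lem:links}
Under $\PP$, $|\om|/n\to\Psi(\beta)$ in $L^1$.
\end{lemma}

\begin{proof}
Fix an integer $J$. Let $N$ be the largest number of link-disjoint circuits
of length at most $J$. Each link is traversed by at most two loops. So at
most $2|\om|/J$ loops traverse more than $J$ links, and each of the other
loops shares links with at most $J$ loops. It follows that
\[
 0\le\ell-\cc\le2|\om|/J+(J+1)N .
\]
Under $\PP_\beta$ the expected number of circuits of length at most $J$ is
at most some $C_J$ independent of $n$. The Mecke formula gives
$\PP_\beta(N\ge r)\le C_J^r/r!$. As $J$ is arbitrary, the Cauchy--Schwarz
inequality yields $\EE_\beta e^{t(\ell-\cc)}=e^{o(n)}$ for every $t>0$.

The event $\{\ell-\cc>\delta n\}$ therefore contributes a
superexponentially small amount to both $Z_n(\beta)$ and
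$\EE_\beta\vt^{\cc}$. Each of these is at least
$\Theta^{-n}e^{-\beta n/2}$. Hence
\[
 \log Z_n(\beta)=\log\EE_\beta\vt^{\cc}+o(n).
\]

Now $\EE_\beta\vt^{\cc}$ is the random-cluster partition function with edge
parameter $\beta/n+O(n^{-2})$. Replacing this parameter by $\beta/n$
changes the logarithm by $O(1)$. The derivative in $\beta$ of the resulting
logarithm, divided by $n$, is locally bounded and converges to
$\Psi(\beta)/\beta-\frac12$ for $\beta\ne\beta_c$. Integrating, we find
\[
 \frac1n\log\EE e^{t|\om|}
 =\frac{\beta(e^t-1)}2+\frac1n\log\frac{Z_n(\beta e^t)}{Z_n(\beta)}
 \longrightarrow\int_0^t\Psi(\beta e^s)\,ds .
\]
Since $\Psi$ is continuous at $\beta$, Chernoff's bound gives the claim.
\end{proof}

\subsection{Balance}

\begin{lemma}\label{lem:balance}
Let $\nu<1$. For a cycle $\cC$, let $\Delta(\cC)$ be the absolute
difference between the numbers of its vertices passed upwards and
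downwards. Then $n^{-1}\sum_{\cC\text{ long}}\Delta(\cC)\to0$ in
probability.
\end{lemma}

\begin{proof}
Let $\chi=\pm1$ on $\cV$ according to the direction, and $\chi=0$ on other
darts. On the complete graph the probe of Section~\ref{sec:exp} with $R=2$
is, with high probability, at least a fixed positive multiple of $\lambda$.
So Lemma~\ref{lem:junction} shows that, for independent $x,y$ with law
$\lambda$, we have $A_T^-\chi(x)\approx A_T^+\chi(y)$ on $\cE$.

The same holds with $y$ replaced by its reverse $\bar y$. But
$A_T^+\chi(\bar y)=-A_T^-\chi(y)\approx-A_T^+\chi(y)$. Hence
$A_T^+\chi(y)\approx0$ on $\cE$. Put $U=\lambda_n(|A_T^+\chi|)\le\fm_n$.
Since $k$ is arbitrary, $\EE U^2\le\EE[\fm_nU]\to0$ as $n\to\infty$ and
then $T\to\infty$. The second part of Lemma~\ref{lem:erg}, applied to
$\chi\one_{\text{long}}$, gives in the same limit
\[
 \MM\big[\one_{\text{long}}(A_T^+\chi)^2\big]\le\EE U+o(1)\to0 .
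\]
Finally, $\chi$ and $A_T^+\chi$ have the same sum over each orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:complete}}

The cycles and $\ell$ depend only on the list of links in order of phase.
Let $\om^-$ be this list without its last entry. Let $\om^+$ be the list
with one independent link appended, having a uniform edge and being a cross
with probability $\nu$. Under $\PP_\beta$ the length of the list is Poisson
with mean $\beta n/2$. So for bounded $g$,
\begin{equation}\label{eq:last}
 \EE\Big[\frac{2|\om|}{\beta n}\,g(\om^-)\Big]
 =\EE\big[g(\om)\,\vt^{\ell(\om^+)-\ell(\om)}\big].
\end{equation}
Let $g$ be a continuous function $h$ of the fraction of vertices in cycles
larger than $K$. One link changes this fraction by $O(K/n)$. By
\eqref{eq:nomeso} it converges to $\fm$, jointly with $\fX$, along a
subsequence. By Lemma~\ref{lem:links}, the left side of \eqref{eq:last}
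tends to $2\beta^{-1}\Psi(\beta)\,\EE h(\fm)$.

The appended link joins two different cycles with conditional probability
$1-\sum_iX_i^2+o(1)$, and then $\ell$ falls by one. Otherwise, if $\nu=1$,
it splits a loop. If $\nu<1$, it splits the loop or leaves $\ell$
unchanged, according to its mark and the relative direction of its
endpoints. By Lemma~\ref{lem:balance} these two outcomes are asymptotically
equally likely. Thus
\[
 \EE\big[\vt^{\ell(\om^+)-\ell(\om)}\,\big|\,\om\big]
 =\vt^{-1}+(\vt_*-\vt^{-1})\sum_iX_i^2+o(1)
\]
in probability, where $\vt_*=\vt$ if $\nu=1$ and $\vt_*=(1+\vt)/2$ if
$\nu<1$. In both cases $\vt_*-\vt^{-1}=(1+\theta)(\vt-1)/\vt$. The sum of
the squares of a $\PD(\theta)$ sample has mean $1/(1+\theta)$. As the
Poisson--Dirichlet law holds, \eqref{eq:last} gives in the limit
\[
 \EE\big[h(\fm)\big(1+(\vt-1)m(\beta)^2\big)\big]
 =\EE\big[h(\fm)\big(1+(\vt-1)\fm^2\big)\big].
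\]
Since $h$ is arbitrary and $\vt\ne1$, we have $\fm=m(\beta)$ almost surely.
All subsequential limits therefore agree, and the theorem follows.\qed

\begin{thebibliography}{99}
\bibitem{AKM} R. Adamczak, M. Kotowski and P. Mi\l o\'s, Phase transition
for the interchange and quantum Heisenberg models on the Hamming graph,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021).
\bibitem{AN} M. Aizenman and B. Nachtergaele, Geometric aspects of quantum
spin states, \emph{Comm. Math. Phys.} 164 (1994).
\bibitem{BKN} V. Betz, A. Klippel and J. Nauth, Improved bounds for
connection probabilities in random loop models, arXiv:2503.17857.
\bibitem{B1} J. E. Bj\"ornberg, Large cycles in random permutations related
to the Heisenberg model, \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{B2} J. E. Bj\"ornberg, The free energy in a class of quantum spin
systems and interchange processes, \emph{J. Math. Phys.} 57 (2016).
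\bibitem{BFU} J. E. Bj\"ornberg, J. Fr\"ohlich and D. Ueltschi, Quantum
spins and random loops on the complete graph, \emph{Comm. Math. Phys.} 375
(2020).
\bibitem{BKLM} J. E. Bj\"ornberg, M. Kotowski, B. Lees and P. Mi\l o\'s,
The interchange process with reversals on the complete graph,
\emph{Electron. J. Probab.} 24 (2019); arXiv:1812.03301.
\bibitem{BGJ} B. Bollob\'as, G. Grimmett and S. Janson, The random-cluster
model on the complete graph, \emph{Probab. Theory Related Fields} 104
(1996).
\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in
quantum spin systems with isotropic and nonisotropic interactions,
\emph{J. Stat. Phys.} 18 (1978).
\bibitem{ES} D. Elboim and A. Sly, Infinite cycles in the interchange
process in five dimensions, arXiv:2211.17023.
\bibitem{GK} H.-O. Georgii and T. K\"uneth, Stochastic comparison of point
random fields, \emph{J. Appl. Probab.} 34 (1997).
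\bibitem{GUW} C. Goldschmidt, D. Ueltschi and P. Windridge, Quantum
Heisenberg models and their probabilistic representations,
\emph{Contemp. Math.} 552 (2011).
\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{GLU} S. Grosskinsky, A. A. Lovisolo and D. Ueltschi, Lattice
permutations and Poisson--Dirichlet distribution of cycle lengths,
\emph{J. Stat. Phys.} 146 (2012).
\bibitem{HH} A. Hammond and T. Helmuth, Directed spatial permutations on
asymmetric tori, arXiv:2306.03064.
\bibitem{IT} D. Ioffe and B. T\'oth, Split-and-merge in stationary random
stirring on lattice torus, \emph{J. Stat. Phys.} 180 (2020).
\bibitem{Is} R. B. Israel, \emph{Convexity in the Theory of Lattice Gases},
Princeton University Press, 1979.
\bibitem{Kl} A. Klippel, Macroscopic loops in the random loop model on
sparse random graphs, arXiv:2604.20514.
\bibitem{LS} R. Lyons and O. Schramm, Indistinguishability of percolation
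clusters, \emph{Ann. Probab.} 27 (1999).
\bibitem{OAI} OpenAI, The spherical magnetization law for the
three-dimensional quantum Heisenberg ferromagnet, preprint, October 2026,
\texttt{github.com/openai/math}.
\bibitem{Pi} J. Pitman, \emph{Combinatorial Stochastic Processes}, Lecture
Notes in Math. 1875, Springer, 2006.
\bibitem{Po} R. Poudevigne-Auboiron, Macroscopic cycles for the interchange
and quantum Heisenberg models on random regular graphs, preprint, 2022.
\bibitem{S} O. Schramm, Compositions of random transpositions,
\emph{Israel J. Math.} 147 (2005).
\bibitem{T} B. T\'oth, Improved lower bound on the thermodynamic pressure
of the spin $1/2$ Heisenberg ferromagnet, \emph{Lett. Math. Phys.} 28
(1993).
\bibitem{U} D. Ueltschi, Random loop representations for quantum spin
systems, \emph{J. Math. Phys.} 54 (2013); arXiv:1301.0811.
\end{thebibliography}
\end{document}
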